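# ISOTROPY OF QUADRATIC FORMS ON REAL SURFACES

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which quadratic forms of dimension at least 5 are isotropic over the function field of a real algebraic surface, for instance over $\mathbb{R}(x,y)$. The Hasse principle for divisorial valuations fails in every such dimension. We show that its only obstruction is an orientation class, carried by the part of the real surface where the form has Lorentzian signature. The local conditions and this class can both be read on a single model with normal crossings, and this gives a decision procedure for isotropy.

## Introduction

Let $K$ be the function field of an algebraic surface over $\mathbb{R}$, and let $q=\langle a_1,\dots,a_d\rangle$ be a nondegenerate quadratic form over $K$. How can one tell whether $q$ has a nontrivial zero?

We answer this question for every $d\ge5$, by a criterion which can be tested algorithmically.

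For real curves the answer goes back to Witt [Wi]: a form of dimension at least 3 is isotropic as soon as it is indefinite at every ordering. On a surface this fails in two ways, shown by the following forms over $\mathbb{R}(x,y)$, where $t=x^2+y^2$:
$$\langle 1,\dots,1,x,y,-xy\rangle,\qquad \langle 1,-t\rangle\perp y\,\langle 1,\dots,1,(t-1)(4-t)\rangle .$$
The first is anisotropic for a local reason, which appears on blowing up the origin. The second is isotropic over the completion at every divisorial valuation. However, on the annulus $1<t<4$, away from $y=0$, it has Lorentzian signature, so its real cone has two nappes. An isotropic vector would select one of them, and no consistent selection is possible around the annulus (Example 5.4).

The second phenomenon is measured by a class $w(q)$ in the first cohomology of the Lorentzian locus, taken modulo algebraic classes. Our main result, Theorem 5.1, says that nothing else can go wrong: *a form of dimension at least 5 is isotropic if and only if it is locally isotropic and $w(q)=0$.* The proof has two parts:

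I: Construction of a smooth isotropic section on the real surface, and approximation of it by an algebraic one.

II: Correction of the approximate solution to an exact one.

Let us recall what was known. The theorem of Bröcker and Prestel, cf. [Pr], tells when some multiple $q\perp\dots\perp q$ is isotropic. In dimension 4 the Hasse principle fails, by Cassels, Ellison and Pfister [CEP]; see [AuSu] for complex varieties. The closest work is that of Benoist [Be]. He proved that forms of dimension at least 5 whose signatures all vanish are isotropic. He also computed the index of the Brauer classes that are unramified, or trivial at all real points, which settles the 5-dimensional forms with such a Clifford invariant. The topological obstruction in [Be, Theorem 0.5] is the counterpart of $w(q)$ for unramified Brauer classes. Here signatures and ramification are arbitrary. Part II follows the Hodge-theoretic method of [Be], and we give the argument in full because our classes are not covered by those theorems.

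In Section 2 we reduce local isotropy to finitely many conditions, define $w(q)$, and show that it vanishes for isotropic forms. Sections 3 and 4 carry out parts I and II. Section 5 contains the criterion and its consequences, and shows that the bound $d\ge5$ cannot be lowered. In Section 6 we derive the decision procedure (Theorem 6.1).

## 1. Notations and Preliminaries

Throughout, $K$ is a finitely generated extension of $\mathbb{R}$ of transcendence degree 2. We assume $\sqrt{-1}\notin K$, since otherwise every form of dimension at least 5 is isotropic by Tsen–Lang. A *model* is a smooth projective surface $S$ over $\mathbb{R}$ with function field $K$. A *curve* $W$ is a prime divisor of a model. It has a valuation $v_W$, a residue field $\kappa(W)$ and a completion $K_W$, and it is *real* if $\kappa(W)$ can be ordered. We write $H^1_{\rm alg}(S(\mathbb{R}))$ for the group of first Stiefel–Whitney classes of algebraic line bundles on $S$.

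For quadratic forms we refer to [La]. We put $\langle\langle a,b\rangle\rangle=\langle1,-a,-b,ab\rangle$, and $B$ is the bilinear form with $B(v,v)=q(v)$. A curve $W$ divides $\{1,\dots,d\}$ into two classes, according to the parity of $v_W(a_i)$. Each class has a *residue form* over $\kappa(W)$, defined up to a scalar. We use four classical facts.

**(1.1)** (Springer) $q$ is isotropic over $K_W$ if and only if one of its two residue forms is isotropic.

**(1.2)** ([Wi, Satz 22]) Over $\kappa(W)$, a form of dimension at least 3 which is indefinite at every ordering is isotropic.

**(1.3)** (Albert) A 6-dimensional form of determinant $-1$ is isotropic if its Clifford invariant is split by a quadratic extension.

**(1.4)** ([ElLa]) A 3-fold Pfister form over $K$ whose signatures all vanish is hyperbolic.

The compact set $S(\mathbb{R})$ lies in an affine open subset of $S$, on which any vector bundle is a direct summand of a trivial one. Hence the Weierstrass theorem gives:

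**(1.5)** Let $P\subset S(\mathbb{R})$ be finite. Every smooth section over $S(\mathbb{R})$ of an algebraic vector bundle is a $C^m$-limit of regular sections having the same $m$-jets at $P$.

Let $G=\mathrm{Gal}(\mathbb{C}/\mathbb{R})$ and $\mathbb{Z}(1)=2\pi i\mathbb{Z}$. For a smooth real surface $V$, étale cohomology with coefficients in $\mathbb{Z}/2$ is the equivariant cohomology $H^*_G(V(\mathbb{C}),\mathbb{Z}/2)$, cf. [Sc]. So a class $\xi$ of degree 2 has an image in the Brauer group of the function field, and Chern classes of line bundles have image zero. The restriction of $\xi$ to $V(\mathbb{R})$ is written uniquely as
$$\xi_0\omega^2+\xi_1\omega+\xi_2,\qquad \xi_k\in H^k(V(\mathbb{R}),\mathbb{Z}/2),$$
where $\omega$ generates $H^1(G,\mathbb{Z}/2)$. The Chern class of a line bundle with Stiefel–Whitney class $\beta$ restricts to $\beta\omega+\beta^2$. We need two more facts, cf. [BeWi, §1.5 and Proposition 2.8].

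**(1.6)** If $V$ is affine and $\mathcal L$ is a $G$-equivariant local system, the restriction $H^3_G(V(\mathbb{C}),\mathcal L)\to H^3_G(V(\mathbb{R}),\mathcal L)$ is injective.

Indeed, the Andreotti–Frankel argument with an invariant Morse function gives $V(\mathbb{C})$ the equivariant homotopy type of a $G$-complex of dimension at most 2. The cohomology relative to the fixed locus is computed by the free cells, so it vanishes in degree 3.

**(1.7)** (Krasnov's real Lefschetz theorem) If $X$ is smooth and projective over $\mathbb{R}$, a class of $H^2_G(X(\mathbb{C}),\mathbb{Z}(1))$ whose image in the real vector space $H^2(X,\mathcal O_X)$ is zero is the Chern class of a line bundle on $X$.

## 2. Walls and the Orientation Class

From now on $d\ge5$. We fix a model $S$ and a divisor $\Delta$, with smooth components and normal crossings, containing the zeros and poles of the $a_i$. The real singular points of $\Delta$ are the *nodes*. The connected components of $\Delta(\mathbb{R})$ minus the nodes are the *edges*, and those of $S(\mathbb{R})\setminus\Delta$ are the *chambers*. The non-real components of $\Delta$ have no real points.

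**Definition 2.1.** *A real curve of $S$ is a* wall *if both of its classes are nonempty. The form $q$ is* locally isotropic *if it is isotropic over $K_W$ for every curve $W$ of every model.*

The term, and the technique of testing a birational condition on the walls of one model with normal crossings, are used in [AcAnBg] for semialgebraic sets.

**Proposition 2.2.** *The form $q$ is locally isotropic if and only if:*

(A) *for each $p\in S(\mathbb{R})$ there are $i\ne j$ with $-a_i/a_j=fh^2$, where $h\in K^*$ and $f$ is regular and positive at $p$;*

(B) *each wall has an isotropic residue form.*

*Proof.* Assume (A) and (B), and let $W$ be a curve of some model. If $W$ is not real, one residue form has dimension at least 3, and (1.2) applies. If $W$ is real and its center on $S$ is a point $p$, then $p$ is real and the function $f$ of (A) is a square in $K_W$. If $W$ is a real curve of $S$, either (B) applies, or there is a single residue form, which is totally indefinite by (A).

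Conversely, local isotropy gives (B) by (1.1). Suppose that (A) fails at $p$, and write $a_i=f_ix^{m_i}y^{n_i}$ with $x,y$ parameters and $f_i$ a unit at $p$. Then the sign of $f_i(p)$ depends only on $(m_i,n_i)$ modulo 2. On the exceptional curve over $p$, each residue form is the sum of a definite real form and $y/x$ times a definite real form. It is therefore definite for some ordering of $\mathbb{R}(y/x)$, and $q$ is anisotropic over the completion. □

In the rest of this section $q$ is locally isotropic. A chamber $\Omega$ is *Lorentzian* if one of the $a_i$ has on $\Omega$ the sign opposite to all the others. We call this $i=i(\Omega)$ the *index* of $\Omega$. An edge is *inner* if the chambers on both sides are Lorentzian. The *Lorentzian locus* $\Theta$ is the union of the Lorentzian chambers and the inner edges. It is open in $S(\mathbb{R})$.

**Lemma 2.3.** *Let $\gamma\subset W$ be an inner edge. If $W$ is not a wall, both sides have the same index. If $W$ is a wall, the sides have different indices $i,j$, the set $\{i,j\}$ is a class with hyperbolic residue form, and the other residue form is anisotropic.*

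*Proof.* Crossing $\gamma$ reverses the signs in one class and keeps them in the other. This proves the first assertion.

For a wall, the signatures $\sigma',\sigma''$ of the residue forms along $\gamma$ satisfy $|\sigma'+\sigma''|=|\sigma'-\sigma''|=d-2$. So one of the forms is binary and indefinite along $\gamma$, and the other is definite there. The second is anisotropic, so the first is hyperbolic by (B). The assertion on indices follows. □

**Construction 2.4** Choose an integer $n_W$ for each curve of $S$, zero for almost all $W$ and even for $W\not\subset\Delta$. For real $W$ we require that the class
$$I_W=\{i\mid v_W(a_i)\equiv n_W \bmod 2\}$$
have an isotropic residue form. Let $\mathcal E_i$ be the invertible sheaf of functions $f$ with $v_W(a_if^2)\ge n_W$ for all $W$. Put $\mathcal E=\bigoplus\mathcal E_i$ and $\mathcal N=\mathcal O(-\sum n_WW)$.

Then $q$ is a quadratic form on $\mathcal E$ with values in $\mathcal N$. It is nondegenerate on the chambers. At a point of an edge contained in $W$, its entries with $i\in I_W$ are units, and the others vanish to order one along $W$.

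A wall is *rigid* if $I_W=\{i,j\}$ has two elements. In that case we also choose one of the two isotropic line subbundles $\ell_W$ of $(\mathcal E_i\oplus\mathcal E_j)|_W$. All these choices together form a *marking*. A vector of $\mathcal E$, at a real point other than a node, is *admissible* if it is isotropic, is not in the radical, and, on a rigid wall, projects into $\ell_W$.

Define a real line bundle $\mathcal T$ on $\Theta$ by taking $\mathcal E_{i(\Omega)}$ on each Lorentzian chamber $\Omega$ and gluing along the inner edges. If the edge is not on a wall, glue by the identity. Otherwise the wall is rigid by Lemma 2.3, and we glue by the isomorphism $\mathcal E_i\to\mathcal E_j$ whose graph is $\ell_W$.

The coordinate of index $i(\Omega)$ of an admissible vector is never zero. Thus *a continuous admissible section over an open part of $\Theta$ orients $\mathcal T$ there.* □

**Definition 2.5.** *The* orientation class *$w(q)$ is the image of $w_1(\mathcal T)$ in the cokernel of the restriction $H^1_{\rm alg}(S(\mathbb{R}))\to H^1(\Theta,\mathbb{Z}/2)$.*

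It does not depend on the marking. Indeed, curves which miss $\Theta$ play no role, and for the others the parity of $n_W$ is forced. Changing $n_W$ by 2, or replacing $\ell_W$ by the other isotropic line, adds the class of $W$ to $w_1(\mathcal T)$. It also follows that $w(q)=0$ if and only if $\mathcal T$ is orientable for some marking.

**Proposition 2.6.** *If $q$ is isotropic, then $w(q)=0$.*

*Proof.* Let $v=(v_1,\dots,v_d)\ne0$ be isotropic. Put $n_W=\min_i v_W(a_iv_i^2)$, and on each rigid wall take for $\ell_W$ the line given by $v$. This is a marking, and $v$ is a section of $\mathcal E$. The locus where $v$ lies in the radical contains no curve, so $v$ orients $\mathcal T$ outside a finite set. Removing finitely many points from a surface induces an injection on $H^1$. □

## 3. Approximation of isotropic sections

In this section we assume that $q$ is locally isotropic, that $w(q)=0$, and that $S(\mathbb{R})\neq\emptyset$. We will prove:

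**Theorem 3.1.** *Either $q$ is isotropic, or a scalar multiple of $q$ contains a subform $\langle1,-s,b_1,b_2,b_3\rangle$ such that, on some model:*

a) *$s$ is regular and positive at every real point;*

b) *$s$ is constant on every real curve along which $b_1,b_2,b_3$ all have odd valuation.*

We begin by improving the model. A node is *pinched* if exactly two of its four quadrants are Lorentzian and they are opposite.

**Lemma 3.2.** *We may assume that no node is pinched.*

*Proof.* Blow up a pinched node and replace $\Delta$ by its total transform. At the two new nodes the Lorentzian quadrants are adjacent. The new Lorentzian locus is $\Theta'=\Theta\cup\gamma$, where $\gamma$ is one of the two edges of the exceptional curve. The kernel of $H^1(\Theta',\mathbb{Z}/2)\to H^1(\Theta,\mathbb{Z}/2)$ is generated by the class dual to $\gamma$, which is the restriction of the class of the exceptional curve. Hence the orientation class is still zero. □

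Now $\Theta$ meets a small disc around any node in a connected or empty set. Fix a marking for which $\mathcal T$ is orientable, and an orientation. An admissible vector over a Lorentzian chamber $\Omega$, or over an adjacent edge, is *positive* if its coordinate of index $i(\Omega)$ is positive. On an inner edge the two sides give the same notion.

Let $\mathcal F\subset\mathcal E$ be the sheaf of sections which project into $\ell_W$ along every rigid wall. The quotient $\mathcal E/\mathcal F$ embeds in a sum of line bundles on curves, so $\mathcal F$ is locally free.

**Proposition 3.3.** *There are a finite set $P\subset S(\mathbb{R})$ and a smooth section $v$ of $\mathcal F$ over $S(\mathbb{R})$, analytic near $P$, such that $q(v)=0$ everywhere and $B(v,\cdot)\ne0$ on $\mathcal E$ outside $P$.*

*Proof.* We construct a section of $\mathcal E$ which is admissible outside $P$, and is an analytic section of $\mathcal F$ near $P$. By Hadamard's lemma it is then a smooth section of $\mathcal F$.

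*Nodes.* Put all nodes in $P$. At a node $p$, let $F$ be the fraction field of the ring $\mathbb{R}\{x,y\}$ of analytic germs, where $\Delta=\{xy=0\}$. By (A), $q$ is isotropic over $F$. Hence the cone $q=0$ minus the origin is smooth and rational over $F$, and satisfies weak approximation.

For each of the two branches $W$, Hensel's lemma gives an isotropic vector of $\mathcal E$ over the completed local ring of $W$ whose reduction is not in the radical, and spans $\ell_W$ if $W$ is rigid. Approximate both by one isotropic vector $v\in F^d$. Multiplying by an element which is a unit along both branches, we make the coordinates of $v$ in a local frame of $\mathcal E$ coprime in the factorial ring $\mathbb{R}\{x,y\}$. Then $v$ is an analytic section of $\mathcal F$, admissible on a punctured disc around $p$. By Lemma 3.2, after replacing $v$ by $-v$ if necessary, it is positive on the part of $\Theta$ in that disc.

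*Edges.* Over an edge $\gamma\subset W$ the admissible vectors form a locally trivial bundle. Up to homotopy the fiber is $\ell_W\setminus\{0\}$ if $W$ is rigid. Otherwise it is the punctured cone of the form indexed by $I_W$, which is indefinite along $\gamma$. So the fiber is connected, unless this form has a single positive or a single negative entry. In that case it has two components, exchanged by $-1$.

Suppose that $\gamma$ is adjacent to a Lorentzian chamber $\Omega$. Then $i(\Omega)\in I_W$, and the positive admissible vectors form a bundle with connected fibers. The germs already chosen at the ends of $\gamma$, if any, are positive. So they extend to a positive section over $\gamma$.

Suppose that $\gamma$ is adjacent to no Lorentzian chamber. If the fibers are connected, we extend as before. If not, $W$ is a wall and its other residue form is indefinite along $\gamma$, since otherwise one side would be Lorentzian. Near a point $p\in\gamma$ there are then analytic coordinates and frames in which $W=\{x=0\}$ and
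$$q=X_1X_2+xX_3X_4+q'(X_5,\dots,X_d),$$
with $\ell_W=\{X_2=0\}$ in the rigid case. The section $(y,0,1,0,\dots,0)$ of $\mathcal F$ is admissible outside $p$, and along $\gamma$ it passes from one component to the other. Inserting it if necessary, and adding $p$ to $P$, we extend $v$ over $\gamma$. This applies also when $\gamma$ is a circle.

*Chambers.* The isotropic vectors outside the radical form a manifold which is submersive over $S(\mathbb{R})$. So $v$ extends to a neighbourhood of $\Delta(\mathbb{R})$, without change near $P$, and positive on $\Theta$.

On each chamber consider the bundle of nonzero isotropic vectors, keeping only the positive ones if the chamber is Lorentzian. Its fiber has the homotopy type of $\mathbb S^{d-2}$, or of $\mathbb S^{k-1}\times\mathbb S^{d-k-1}$ with $2\le k\le d/2$. The fiber being connected, $v$ extends to the complement of a small disc in the chamber.

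Since $d\ge5$, the fiber is simply connected unless $k=2$, so only this case remains. On the disc write $q=\pm(|Z_1|^2-|Z_2|^2-X_5^2-\dots-X_d^2)$ in analytic frames, with $Z_1,Z_2\in\mathbb{C}$. Loops in the fiber are classified by the winding number of $Z_1$. If $z$ is a complex coordinate on the disc, every winding number is realized by a section $(z^m,z^m,0,\dots,0)$ or its conjugate. We fill in the disc with the appropriate one and add its center to $P$. □

*Proof of Theorem 3.1.* Let $\rho$ be the distance to $P$, with $\rho=1$ if $P$ is empty. Using a metric, let $u$ be the section of $\mathcal E\otimes\mathcal N^{-1}$ dual to the linear form $B(v,\cdot)$. By Łojasiewicz's inequality, $B(v,u)\ge c\rho^m$ for some $c>0$ and $m$.

By (1.5) there are regular sections $v'$ of $\mathcal F$ and $u'$ of $\mathcal E\otimes\mathcal N^{-1}$ which differ from $v$ and $u$ by at most $\varepsilon\rho^{2m+1}$. For small $\varepsilon$ we get $B(v',u')\ge c\rho^m/2$ and $|q(v')|=O(\varepsilon\rho^{2m+1})$. Therefore
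$$s=1-\frac{q(v')\,q(u')}{B(v',u')^2}$$
satisfies $|s-1|=O(\varepsilon\rho)$, and extends to a continuous positive function on $S(\mathbb{R})$. If $a=q(v')$ is zero in $K$, then $q$ is isotropic. Otherwise the plane spanned by $v',u'$ gives a decomposition
$$a^{-1}q\simeq\langle1,-s\rangle\perp\psi,\qquad\dim\psi=d-2\ge3 .$$

Let $\Sigma$ be the set of real curves of $S$ on which $s$ is not constant, and let $W\in\Sigma$. The section $q(v')$ of $\mathcal N$ does not vanish along $W$, for otherwise $s=1$ there. Hence $v_W(a)=n_W$, and $W$ is not rigid, because $v'$ is a section of $\mathcal F$. So $a^{-1}q$ is integral on $\mathcal E$ at $W$, and its reduction has rank $\#I_W\ge3$. The vectors $v'$ and $au'$ span a unimodular plane, so the orthogonal complement has nonzero reduction. Thus $\psi$ represents a unit at $W$.

At all but finitely many curves a fixed diagonalization of $\psi$ is unimodular. By weak approximation we can write $\psi\simeq\langle b_1\rangle\perp\psi'$, with $b_1$ of even valuation at the finitely many exceptions in $\Sigma$.

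Let $W$ be one of the finitely many curves of $\Sigma$ where $v_W(b_1)$ is odd. Over $K_W$ the form $\psi$ is unimodular and represents $b_1$, so it is isotropic. Hence $\psi\simeq\langle b_1,-b_1\rangle\perp\psi_0$ over $K_W$, with $\psi_0$ unimodular and nonzero. By Witt cancellation, $\psi'$ represents a unit of $K_W$. So $\psi'$ contains a subform $\langle b_2,b_3\rangle$ with $b_2$ of even valuation at all these $W$. This gives b) for the curves of $S$.

Finally, blow up until $s$ is a morphism to $\mathbb P^1$. Then a) holds by continuity, and $s$ is constant on the real exceptional curves, so b) holds as well. □

## 4. Forms of dimension five

This section is devoted to the following result, in which $S(\mathbb{R})$ may be empty.

**Theorem 4.1.** *A form $\varphi=\langle1,-s,b_1,b_2,b_3\rangle$ satisfying a) and b) of Theorem 3.1 on a model $S$ is isotropic.*

Put $b=-b_1b_2$, $c=-b_1b_3$, $e=b_1b_2b_3$, and
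$$\alpha=(b,c)+(s,e)\in\mathrm{Br}(K).$$
We will split $\alpha$ by a quadratic extension. As in [Be], we first find a double cover on which $\alpha$ comes from an integral cohomology class. Then we move the cover, by Green's infinitesimal argument (cf. [Vo, §5.3]), until that class becomes algebraic modulo 2.

Conditions a) and b) survive blowing up. So we assume that the zeros and poles of $s,b_1,b_2,b_3$ form a divisor with smooth components and normal crossings. Let $C$ be the union of its real components along which all the $b_i$ are odd. Let $D$ be the union of its non-real components and of the real ones along which $b$ or $c$ is odd. Let $\delta$ be the canonical section of $\mathcal O(D)$, and $U=S\setminus D$.

The divisors of $b$ and $c$ are even on $U$, so their signs are locally constant on $U(\mathbb{R})$. Let $\Xi$ be the union of the components of $U(\mathbb{R})$ where both are negative.

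**Lemma 4.2.** *There is $\xi\in H^2_G(U(\mathbb{C}),\mathbb{Z}/2)$ with image $\alpha$, such that $\xi_0=0$ outside $\Xi$ and $\xi_1=0$ on $\Xi$.*

*Proof.* The functions $b,c,s$ define classes $(b),(c),(s)$ of degree 1 on $U$, and $e$ defines one on $U\setminus C$. Let $L_b,L_c$ be the line bundles on $U$ given by half the divisors of $b,c$, and let $\beta,\beta'$ be their Stiefel–Whitney classes. On $U(\mathbb{R})$ we have $(b)=b_0\omega+\beta$ and $(c)=c_0\omega+\beta'$, where $b_0,c_0$ are the indicator functions of negative sign. So
$$\xi'=(b)(c)+c_1(L_b)+c_1(L_c)$$
has image $(b,c)$. It satisfies $\xi'_0=b_0c_0$, and $\xi'_1=b_0\beta'+c_0\beta+\beta+\beta'$ vanishes on $\Xi$.

Let $Y\subset U(\mathbb{C})$ be the closed set where $\mathrm{Re}(s)\le0$. By a) and b), it misses $U(\mathbb{R})$ and $C(\mathbb{C})$. Outside $Y$, the principal square root of $s$ trivializes the double cover $z^2=s$ equivariantly. So $(s)$ comes from a class with supports in $Y$. By excision we may multiply this class by $(e)$, and obtain a class $\xi''$ on $U(\mathbb{C})$ with supports in $Y$. Its image is $(s,e)$, and it vanishes on $U(\mathbb{R})$. Take $\xi=\xi'+\xi''$. □

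**Lemma 4.3.** *There is a continuous section $r_0$ of $\mathcal O(-D)$ over $S(\mathbb{R})$ such that, for every continuous section $r$ close enough to $r_0$, the function $f=\delta r$ has the following properties:*

1) *$f<0$ on $\Xi$;*
2) *each component of $\{f<0\}$ lies in $\Xi$ or in an open disc contained in $U(\mathbb{R})$;*
3) *no component of $\{f>0\}$ is compact.*

*Proof.* Near any point of $\overline\Xi$, a local equation of $D$ has constant sign on $\Xi$. At a smooth point of $D$ this holds because $b$ or $c$ is odd there. At a crossing it holds because one of $b,c,bc$ is odd along both branches. So we can define $r_0$ on $\overline\Xi$, without zeros and with $\delta r_0<0$ on $\Xi$.

Cut each other component of $U(\mathbb{R})$ into an open disc by removing a compact graph. We use disjoint arcs ending on $D(\mathbb{R})$ or, for a compact component, a bouquet of loops. We arrange that the ends of all the arcs are distinct smooth points of $D$. Define $r_0$ on these graphs, without zeros and with $\delta r_0\ge0$. At an end lying in $\overline\Xi$ the sign agrees with the previous choice, since the arc arrives from the side opposite to $\Xi$.

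Finally, prescribe $\delta r_0<0$ at one point of each disc, and extend $r_0$ continuously. Any $r$ with the same sign as $r_0$ on the compact set where it was prescribed has the three properties. □

The next lemma uses an elementary transformation to kill an obstruction group, as in [dJ]. We write $\mathcal End_0$ for traceless endomorphisms.

**Lemma 4.4.** *There is a rank 2 vector bundle $E$ on $S$, trivial on a Zariski neighbourhood of $S(\mathbb{R})$, with $H^2(S,\mathcal End_0E(-D))=0$.*

*Proof.* A general positive definite form of large degree cuts out a smooth geometrically connected curve $\Gamma$ without real points, such that $H^0(S,K_S+D-\Gamma)=0$. Choose a surjection $\mathcal O_\Gamma^2\to\theta$ onto a line bundle of degree greater than $(K_S+D+\Gamma)\cdot\Gamma$, and call its kernel $\ell$. Put $E=\ker(\mathcal O_S^2\to\theta)$.

By Serre duality we must show that any section $A$ of $\mathcal End_0E(K_S+D)$ is zero. It is a traceless matrix with at most a simple pole along $\Gamma$. Its polar part kills $\ell$, so it factors through $\theta$ and vanishes for degree reasons. Then $A|_\Gamma$ preserves $\ell$, with some eigenvalue $\tau$, and the same argument gives $A|_\Gamma-\tau=0$. Since $A$ is traceless, $A|_\Gamma=0$. Hence $A=0$ by the choice of $\Gamma$. □

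**Construction 4.5** Let $H$ be very ample, $E_k=E\otimes H^{2k}$ and $L=\det E_k$. A positive definite quadratic form trivializes $H^2$, hence $E_k$ and $L$, over $S(\mathbb{R})$. Take sections $\sigma$ of $E_k$ and $\chi$ of $\mathcal End_0E\otimes L(-D)$. Let $\nu$ be the nilpotent $L$-valued endomorphism $u\mapsto(\sigma\wedge u)\sigma$, and put
$$\Phi=\nu+\delta\chi,\qquad f=-\det\Phi=\delta r,\qquad r=\mathrm{tr}(\nu\chi)-\delta\det\chi .$$

The continuous data $\sigma=(1,0)$ and $\chi=\begin{pmatrix}0&0\\ r_0&0\end{pmatrix}$ give $r=r_0$. By the Weierstrass theorem, for all large $k$ there is therefore a nonempty open set of algebraic pairs $(\sigma,\chi)$ for which $f$ satisfies Lemma 4.3. Take $k$ so large that, moreover, $L$ is ample, $E_k$ and $\mathcal End_0E\otimes L(-D)$ are globally generated, and
$$H^1(S,\mathcal End_0E\otimes L(-D))=0.$$

Choose $\sigma$ general, so that it has no zero on $D$, and then $\chi$ general. Then $\Phi$ vanishes at no complex point: on $D$ it equals $\nu$, and elsewhere vanishing imposes three conditions. By Bertini's theorem, $R=\{r=0\}$ is smooth and meets $D$ transversally at smooth points. Indeed, $r|_D=\mathrm{tr}(\nu\chi)$ moves in a linear system without base points, and off $D$ the section $\Phi$ is transversal to the cone $\det=0$.

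Let $\mathcal B\subset H^0(S,L^2(-D))$ be the Zariski open set of sections $r'$ whose zero locus $R'$ is smooth and meets $D$ in this way. The double cover $T_{r'}=\{z^2=\delta r'\}$ has ordinary double points over the crossings of $D+R'$. The minimal resolutions $\pi:X_{r'}\to S$ form a smooth projective family over $\mathcal B$, with an involution $\iota$. The preimages $Z_{r'}$ of $D\cup R'$ form a divisor with relative normal crossings. We have
$$H^2(X_{r'},\mathcal O)=H^2(T_{r'},\mathcal O)=H^2(S,\mathcal O)\oplus H^2(S,L^{-1}),$$
where the second summand is the anti-invariant part. We omit the subscript when $r'=r$. □

**Lemma 4.6.** *There is $\lambda\in H^2_G(X(\mathbb{C}),\mathbb{Z}(1))$ whose restriction to $X\setminus Z$ is anti-invariant and reduces to $\pi^*\xi$ modulo 2.*

*Proof.* The surface $V=S\setminus(D\cup R)$ is affine. Let $\mathcal L$ be the anti-invariant part of $\pi_*\mathbb{Z}(1)$ on $V(\mathbb{C})$. It is a local system of rank one, with no monodromy on $V(\mathbb{R})$ because $L$ is trivial there. As an equivariant sheaf it is $\mathbb{Z}(1)$ on $\{f>0\}$. On $\{f<0\}$ conjugation exchanges the sheets, and it is $\mathbb{Z}$.

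On $\{f<0\}$, Lemmas 4.2 and 4.3 give $\xi=\xi_0\omega^2+\xi_2$, and both terms lift to $\mathbb{Z}$. The components of $\{f>0\}$ miss $\Xi$ and have the homotopy type of graphs. There $\xi=\xi_1\omega$, which lifts to $\mathbb{Z}(1)$.

So the Bockstein of $\xi$ in $H^3_G(V(\mathbb{C}),\mathcal L)$ vanishes on $V(\mathbb{R})$, and it is zero by (1.6). A lift of $\xi$ to $\mathcal L$ gives an anti-invariant class on $X\setminus Z$ which reduces to $\pi^*\xi$.

By purity, this class extends to $X$ if its residue in $H^1_G(Z_{\rm reg}(\mathbb{C}),\mathbb{Z})$ vanishes. That group embeds in the torsion free group $H^1(Z_{\rm reg}(\mathbb{C}),\mathbb{Z})$, on which $\iota$ acts trivially. Indeed, $\iota$ fixes the ramification curves, and acts by $z\mapsto-z$ on the copies of $\mathbb{C}^*$ coming from the exceptional curves. As the residue is anti-invariant, it is zero. □

Classes of $H^2_G(X(\mathbb{C}),\mathbb{Z}(1))$ can be transported to $X_{r'}$, for real $r'$ near $r$. We write $\eta^{0,2}(r')$ for the image in $H^2(X_{r'},\mathcal O)$ of the transport of $\eta$.

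Since $\Phi$ is nowhere scalar, the cokernel of $\Phi-z$ is a line bundle $\mathcal M$ on $T$. Its direct image is $E$, with $z$ acting as $\Phi$. This is the usual spectral construction, cf. [BNR]. Let $\mu$ be the Chern class of the pull-back of $\mathcal M$ to $X$.

**Lemma 4.7.** *The maps $\lambda^{0,2}$ and $\mu^{0,2}$ take values in $H^2(S,L^{-1})$. The second vanishes at $r$ and is a submersion there.*

*Proof.* Rationally, $\lambda+\iota^*\lambda$ is a combination of components of $Z$, and $\mu+\iota^*\mu$ comes from a line bundle on $S$. Both remain algebraic in the family, which gives the first assertion. Also $\mu^{0,2}(r)=0$, since $\mu$ is algebraic on $X$.

Let $g\in H^0(S,L^2(-D))$. Up to a nonzero constant, the derivative of $\mu^{0,2}$ in the direction $g$ is the obstruction $o(g)$ to extending the line bundle to first order. As $H^2(X,\mathcal O)=H^2(T,\mathcal O)$, this is also the obstruction to extending $\mathcal M$ to $\{z^2=f+\varepsilon\delta g\}$, where $\varepsilon^2=0$. We must show that the linear map $o$ is onto $H^2(S,L^{-1})$.

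Consider the complex
$$\mathcal C=\big[\mathcal End_0E\xrightarrow{\ [\Phi,\,\cdot\,]\ }\mathcal End_0E\otimes L\big]$$
in degrees 0 and 1. Since $\Phi$ vanishes nowhere, its kernel is $L^{-1}$, spanned by $\Phi$, and its cokernel is $L^2$, through $\mathrm{tr}(\Phi\,\cdot)$. We get an exact sequence
$$\mathbb H^1(\mathcal C)\to H^0(L^2)\xrightarrow{\ \partial\ }H^2(L^{-1})\to\mathbb H^2(\mathcal C).$$
If $o(g)=0$, the direct image of an extension of $\mathcal M$ is a first order deformation of $(E,\Phi)$ with $-\det\Phi=f+\varepsilon\delta g$. Its traceless part is a class in $\mathbb H^1(\mathcal C)$ with image $\delta g$. Thus $o(g)=0$ implies $\partial(\delta g)=0$, and the rank of $o$ is at least that of $g\mapsto\partial(\delta g)$.

The latter map is the composite
$$H^0(L^2(-D))\to H^2(L^{-1}(-D))\to H^2(L^{-1}),$$
where the first arrow comes from the same sequence for $\mathcal C(-D)$. That arrow is onto, because $\mathbb H^2(\mathcal C(-D))=0$ by Lemma 4.4 and the choice of $k$. The second is onto because $D$ has dimension one. So $o$ is onto. □

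*Proof of Theorem 4.1.* By Lemma 4.7 and the implicit function theorem, for every large integer $N$ the equation
$$\mu^{0,2}(r')+\frac1{2N}\lambda^{0,2}(r')=0$$
has a real solution $r'$ near $r$. By (1.7), $\lambda+2N\mu$ is the Chern class of a line bundle on $X_{r'}$. Its reduction modulo 2 on $X_{r'}\setminus Z_{r'}$ is still $\pi^*\xi$, because the family of pairs is equivariantly locally trivial and $\pi^*\xi$ is defined on the whole family of complements. Hence the function field of $X_{r'}$, a quadratic extension of $K$, splits $\alpha$.

The form $\varphi\perp\langle se\rangle$ is Witt equivalent to $b_1\langle\langle b,c\rangle\rangle\perp\langle\langle s,e\rangle\rangle$, so its Clifford invariant is $\alpha$. By (1.3) it is isotropic. Therefore $\varphi$ represents its determinant $-se$, and $\varphi\simeq\langle-se\rangle\perp\varphi'$ with $\varphi'$ similar to a 2-fold Pfister form. So $\varphi$ is similar to a subform of a 3-fold Pfister form.

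By a), $s$ is totally positive, so that Pfister form is indefinite at every ordering. It is hyperbolic by (1.4), and its 5-dimensional subforms are isotropic. □

## 5. The isotropy criterion

We can now put the two parts together.

**Theorem 5.1.** (Isotropy criterion) *Let $q$ be a nondegenerate form of dimension $d\ge5$ over $K$, and let $(S,\Delta)$ be as in Section 2. Then $q$ is isotropic if and only if it is locally isotropic, that is, (A) and (B) hold, and $w(q)=0$.*

*Proof.* Necessity is given by Propositions 2.2 and 2.6. For sufficiency, apply Theorem 3.1 and then Theorem 4.1. If $S(\mathbb{R})=\emptyset$, Theorem 4.1 applies directly to a scalar multiple of any 5-dimensional subform. □

**Corollary 5.2.** *a) A locally isotropic form of dimension $d\ge5$ which has signature $\pm(d-2)$ at no ordering is isotropic.*

*b) Let $j$ be the least Witt index of $q$ over the fields $K_W$. If the anisotropic part of $q$ has dimension at least 5, the Witt index of $q$ over $K$ is $j$ or $j-1$.*

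*Proof.* In a), $\Theta$ is empty. For b), suppose that the anisotropic part has Witt index at least 2 over every $K_W$. Using the exceptional curve over a point of a chamber, we see that this form has no Lorentzian chamber. So it is isotropic, a contradiction. □

**Corollary 5.3.** *If $s_1,\dots,s_5$ are nonzero sums of squares in $K$, then $s_5=s_1f_1^2+\dots+s_4f_4^2$ for some $f_i\in K$.*

*Proof.* The form $\langle s_1,\dots,s_4,-s_5\rangle$ satisfies (A) and has no walls. The bundle $\mathcal T$ is the restriction of the algebraic bundle $\mathcal E_5$, so $w=0$. □

**Example 5.4** The orientation class is needed for every $d\ge5$, already over $\mathbb{R}(x,y)$. Let $t=x^2+y^2$, $g=(t-1)(4-t)$ and
$$q=\langle1,-t\rangle\perp y\langle1,\dots,1,g\rangle .$$

To check local isotropy it suffices to consider a real curve $W$, for which $v_W(t)=2\min(v_W(x),v_W(y))$. If $v_W(t)\ne0$, then $-g$ is a square in $K_W$. If $v_W(t)=0<v_W(y)$, then $t$ is a square in $K_W$. If $v_W(t)=v_W(y)=0$, then $\langle1,-t,y\rangle$ is isotropic over $K_W$ by (1.2).

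Now suppose that coprime polynomials $X_1,\dots,X_d$ satisfy
$$X_1^2-tX_2^2+y(X_3^2+\dots+X_{d-1}^2+gX_d^2)=0 .$$
Changing the sign of $X_1$ if necessary, we have $X_1=xX_2$ on the line $y=0$. Moreover $X_2$ is not identically zero on this line. Otherwise $y$ would divide $X_1$ and $X_2$, and then all the $X_i$, because $g>0$ on a segment of the line.

Choose a circle centered at the origin, of radius $\rho\in(1,2)$, which misses the common zeros of the $X_i$ and has $X_2(\pm\rho,0)\ne0$. Then $X_2$ has no zero on the upper half circle, and $X_1$ has none on the lower one. So $X_1/X_2$ has the same sign at $(\rho,0)$ and $(-\rho,0)$. But its values there are $\rho$ and $-\rho$. Hence $q$ is anisotropic. □

**Remark 5.5** The criterion does not extend to $d=4$. Let $M=1-3x^2y^2+x^4y^2+x^2y^4$ be Motzkin's nonnegative polynomial. The form $\langle1,1,1,-M\rangle$ is locally isotropic by (1.1) and (1.2). It has no walls, and $\mathcal T$ is algebraic. Nevertheless it is anisotropic, by [CEP]. □

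## 6. Decision procedure for isotropy

Let $\mathbb{R}_0$ be the field of real algebraic numbers. Suppose that $K$ has a model $S_0$ defined over $\mathbb{R}_0$, and consider forms with coefficients in $\mathbb{R}_0(S_0)$.

Fix finitely many curves whose classes generate $H^1_{\rm alg}(S_0(\mathbb{R}))$. By semialgebraic triviality they may be taken over $\mathbb{R}_0$. For $K=\mathbb{R}(x,y)$, one line of $\mathbb P^2$ suffices. In general this list is part of the description of the algorithm for $K$, and we do not claim to compute it from $S_0$.

**Theorem 6.1.** *For each such field $K$, and in particular for $\mathbb{R}(x,y)$, the isotropy of quadratic forms of dimension at least 5 is decidable.*

*Proof.* The following procedure tests the conditions of Theorem 5.1.

1. Diagonalize $q$, and blow up $S_0$ until the zeros and poles of the entries lie in a divisor $\Delta$ with smooth components and normal crossings. The pull-backs of the fixed curves and the exceptional curves generate $H^1_{\rm alg}(S(\mathbb{R}))$.
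2. Triangulate $S(\mathbb{R})$ compatibly with $\Delta$ and these curves, cf. [BCR]. Test (A) at each node, and at one point of each edge and each chamber. If it fails, return NO.
3. Test (B) on each wall. By (1.2), a residue form of dimension at least 3 is isotropic exactly when it is indefinite along every edge of the wall. A binary one is isotropic exactly when minus its determinant is a square, which is decided by factoring a quadratic polynomial over the function field of the wall. If (B) fails, return NO.
4. Choose a marking. The bundle $\mathcal T$ has explicit semialgebraic transition functions, so $w_1(\mathcal T)$ can be computed on a subdivision of the triangulation. Decide by linear algebra over $\mathbb{Z}/2$ whether it is the restriction of an algebraic class. Return YES if it is, and NO otherwise. □

When the answer is YES, Tarski's principle gives an isotropic vector with coefficients in $\mathbb{R}_0(S_0)$, and one can be found by enumeration.
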